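\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Kl}{Kl}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\theoremstyle{definition}
\newtheorem{ex}[subsubsection]{Example}

\begin{document}
\title[Slope gaps and the Lang--Trotter problem]{Slope gaps and the Lang--Trotter problem\\ in characteristic $p$}
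\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an $\ell$-adic local system with connected reductive monodromy group on a smooth variety over $\BF_q$, and let $N=q^m$. We prove that the proportion of $\BF_N$-points with a prescribed Frobenius polynomial is $O(N^{-h/(2h+2)+\varepsilon})$, where $h$ is the sum of the values of the simple roots on the generic Newton coweight. This exponent does not deteriorate with the rank, as the exponents given by sieve and equidistribution methods do.

We deduce that in a generically ordinary family of abelian varieties with infinite monodromy, of any dimension, each isogeny class accounts for a proportion $O(N^{-1/4+\varepsilon})$ of the fibers. We also show that Kloosterman sums in a fixed odd characteristic $p$ take $\gg N^{1-4/(p+3)-\varepsilon}$ distinct values.

The saving $N^{-1/2}$ of Lang and Trotter is approached as $h\to\infty$, but it is not attained.
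\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Throughout, $k$ is a field with $q$ elements and of characteristic $p$, and $X$ is a smooth geometrically connected variety over $k$ of dimension $d\ge1$. We write $k_m$ for the extension of $k$ of degree $m$, and we put $N:=q^m$. The number $\varepsilon>0$ is arbitrary. Implied constants may depend on $\varepsilon$, on $X$ and on the given sheaves. They never depend on $m$ or on the values being prescribed.

\subsection{The main theorem}

\subsubsection{The problem}
How often can Frobenius have a given trace, or a given characteristic polynomial, on the fibers of a family over $X$? This is the function field form of the upper bound problem of Lang and Trotter \cite{LT,K3}. For a non-isotrivial family of elliptic curves, class number formulas show that the proportion of such points in $X(k_m)$ is $O(N^{-1/2+\varepsilon})$. In higher rank, all general bounds known to us save a power of $N$ whose exponent tends to $0$ as the rank grows, see Remark~\ref{r:earlier}. We replace the rank by an invariant of the generic Newton polygon. For generically ordinary families this removes the dependence on the rank.

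\subsubsection{Sheaves and their slopes}\label{sss:facts}
Fix a prime $\ell\ne p$ and embeddings of $\Qbar$ into $\Qbar_\ell$ and $\Qbar_p$. Let $v$ be the valuation of $\Qbar_p$ with $v(p)=1$. For $x\in X(k_m)$, let $F_x\in\pi_1(X)$ be the geometric Frobenius relative to $k_m$. By a \emph{sheaf} we mean a lisse $\Qbar_\ell$-sheaf on which the eigenvalues $\alpha$ of every $F_x$ are algebraic. Its \emph{slopes} at $x$ are the numbers $v(\alpha)/v(N)$.

An irreducible sheaf is the twist, by a character $F_x\mapsto c^m$ with $c\in\Qbar^\times$, of an irreducible sheaf whose determinant has finite order \cite[1.3.4]{De1}. We call sheaves of the latter kind \emph{normalized}. We use two theorems about them.

(A) The Frobenius polynomials of a normalized sheaf have coefficients in one number field. Their roots have absolute value $1$ at every place of $\Qbar$ not above $p$, archimedean or not \cite[VII.6--VII.7]{Laf}, \cite{De2}.

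(B) For a normalized sheaf there is an overconvergent $F$-isocrystal on $X$, with coefficients in $\Qbar_p$, having the same Frobenius polynomials. This is due to Abe \cite{Ab} for curves and to Kedlaya \cite{Ke2} in general.

By (B) and the Grothendieck--Katz specialization theorem \cite{K1}, the slopes of any sheaf take finitely many values as $x$ varies, and they are constant on a dense open subset. The slopes on this subset are the \emph{generic slopes}.

\subsubsection{Dominant eigenvalues}\label{sss:dominant}
We say that a sheaf $\E$ of rank $\ge2$ \emph{has a dominant eigenvalue} if its smallest generic slope has multiplicity one. The \emph{gap} of $\E$ is then the difference between its two smallest generic slopes. If the slopes at $x$ are generic, we write $\lambda(x)$ for the eigenvalue of $F_x$ of smallest slope.

Let $\E_1,\dots,\E_r$ have dominant eigenvalues $\lambda_1,\dots,\lambda_r$. We call them \emph{dependent} if there are a non-zero $a\in\BZ^r$, a number $c\in\Qbar^\times$ and a dense open $U\subset X$ such that
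\[
c^{-m}\lambda_1(x)^{a_1}\cdots\lambda_r(x)^{a_r}
\]
is a root of unity for all $m$ and all $x\in U(k_m)$. Otherwise we call them \emph{independent}.

\begin{theorem}\label{t:main}
Let $\E_1,\dots,\E_r$ be independent sheaves with dominant eigenvalues. Let $s_i$ be the minimum of $1$ and the gap of $\E_i$, and set $h:=s_1+\dots+s_r$. For $\tau\in\Qbar^r$ put
\[
n_m(\tau):=\#\{x\in X(k_m)\mid \tr(F_x,\E_i)=\tau_i\text{ for all }i\}.
\]
Then

(i) $\max_\tau n_m(\tau)\ll N^{d-\frac{h}{2h+2}+\varepsilon}$;

(ii) $\sum_\tau n_m(\tau)^2\ll N^{2d-\frac{h}{h+2}+\varepsilon}$;

(iii) for large $m$, the number of $\tau$ with $n_m(\tau)\ne0$ is $\gg N^{\frac{h}{h+2}-\varepsilon}$.
\end{theorem}

We prove this in \S\ref{s:proof}. The trace of $F_x$ determines $\lambda_i(x)$ modulo a high power of $p$. Up to a constant twist, $\lambda_i$ is a $p$-adic \emph{character} of a fundamental group. So the problem can be attacked with sheaves of rank one, whatever the rank of $\E_i$. The gaps control how fast the conductors of these rank one sheaves grow.

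\begin{cor}\label{c:irreducible}
Let $\E$ be an irreducible sheaf with a dominant eigenvalue and with gap $s$. Then each value of $\tr(F_x,\E)$ is taken at $O(N^{d-\frac{s}{2s+2}+\varepsilon})$ points of $X(k_m)$.
\end{cor}

\begin{rem}\label{r:limits}
These results fall short of the Lang--Trotter bound, since $h/(2h+2)<1/2$. They also say nothing about the trace of a sheaf whose smallest slope is multiple, such as the $H^1$ of an ordinary abelian scheme of dimension $\ge2$. For such sheaves we have to prescribe the whole Frobenius polynomial.
\end{rem}

\subsection{Frobenius polynomials}

\subsubsection{The invariant $h(\E)$}\label{sss:G}
Let $\E$ be a semisimple sheaf and let $G$ be the Zariski closure of the image of $\pi_1(X)$. Suppose that $G$ is connected. Choose a maximal torus $T$ and a system of simple roots $\alpha_i$. By \S\ref{sss:facts}, applied to finitely many representations of $G$, there are a dominant rational coweight $\nu$ and a dense open $U\subset X$ with the following property. For $x\in U(k_m)$, the semisimple part of $F_x$ is conjugate to an element $\gamma_x\in T$ such that
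\[
v(\chi(\gamma_x))=\langle\chi,\nu\rangle\, v(N)\quad\text{for all characters $\chi$ of $T$.}
\]
This $\nu$ is the generic Newton coweight of Drinfeld and Kedlaya \cite[Prop.~8.5.1]{DK}. They proved that
\begin{equation}\label{e:gaps}
0\le\langle\alpha_i,\nu\rangle\le1\quad\text{for all }i,
\end{equation}
see \cite[Thm.~8.6.3]{DK}. Set $h(\E):=\sum_i\langle\alpha_i,\nu\rangle$.

\begin{theorem}\label{t:G}
In the situation of \S\ref{sss:G}, let $n_m(P)$ be the number of $x\in X(k_m)$ such that $F_x$ has characteristic polynomial $P$ on $\E$. These numbers satisfy the estimates (i)--(iii) of Theorem~\ref{t:main} with $h=h(\E)$.
\end{theorem}

\begin{rem}\label{r:regular}
Suppose that the generic slopes of $\E$ are distinct and differ by integers. Every root is a difference of two weights of $\E$, so $\langle\alpha_i,\nu\rangle$ is a non-zero integer. By \eqref{e:gaps}, $h(\E)$ is the semisimple rank of $G$. Here the estimates \emph{improve} as the group grows, and the exponent in (iii) tends to $1$. If $d=1$, this limit is the best possible.
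\end{rem}

\subsection{Applications to families of varieties}

\begin{theorem}\label{t:abelian}
Let $A$ be an abelian scheme over $X$ with ordinary generic fiber and infinite geometric $\ell$-adic monodromy.

(i) Each $k_m$-isogeny class contains $A_x$ for $O(N^{d-1/4+\varepsilon})$ points $x\in X(k_m)$.

(ii) For large $m$, the fibers $A_x$, $x\in X(k_m)$, fall into $\gg N^{1/3-\varepsilon}$ isogeny classes.

(iii) Let $L$ be a number field. There are $O_L(N^{d-1/4+\varepsilon})$ points $x\in X(k_m)$ such that all Frobenius eigenvalues of $A_x$ lie in $L$.
\end{theorem}

Statement (iii) concerns the second question of Lang and Trotter, on Frobenius fields. Statement (i) applies to the tricanonical family of curves of any genus $g\ge2$: a given zeta function belongs to a proportion $O(N^{-1/4+\varepsilon})$ of its members.

\begin{ex}
Let $X$ parametrize the smooth hypersurfaces of degree $D\ge n+2$ in $\BP^{n+1}$, and let $\E$ be the primitive cohomology of degree $n$. By Illusie's theorem \cite{Il}, the generic slopes are $0,1,\dots,n$, with the primitive Hodge numbers as multiplicities.

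If $n$ is odd then $G$ is the group of symplectic similitudes \cite[\S4.4]{De1}, so $h(\E)=(n+1)/2$. Thus a given zeta function belongs to a proportion $O(N^{-\frac{n+1}{2n+6}+\varepsilon})$ of the hypersurfaces, with an exponent independent of $D$.

If $D=n+2$, with $n$ of either parity, then $\E$ is irreducible and has a dominant eigenvalue with gap $1$. By Corollary~\ref{c:irreducible}, the Calabi--Yau hypersurfaces with a given \emph{number of points} form a proportion $O(N^{-1/4+\varepsilon})$.
\end{ex}

\begin{rem}\label{r:earlier}
Earlier methods use equidistribution of Frobenius in $G(\BF_\ell)$ or in a compact form of $G$, and they pay for the dimensions of the representations of these groups. For abelian varieties of dimension $g$, Kowalski's large sieve \cite{Ko} saves an exponent of order $g^{-2}$. The bounds over number fields in \cite{Se,Be,CDSS}, which assume the Riemann hypothesis, also weaken as the group grows.

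The advantage of passing to abelian extensions is familiar from \cite{Se,MMS}, where it is gained by restricting to a Borel subgroup. Here the slope filtration supplies the abelian extensions at no cost. For Drinfeld modules, Zywina \cite{Zy} used a wildly ramified representation to obtain Lang--Trotter bounds.
\end{rem}

\subsection{An application to Kloosterman sums}
Let $k=\BF_p$ with $p$ odd. Fix a non-trivial character $\psi$ of $\BF_p$, and for $a\in k_m^\times$ put
\[
\Kl(a):=\sum_{y\in k_m^\times}\psi\bigl(\Tr_{k_m/k}(y+a/y)\bigr).
\]

\begin{theorem}\label{t:Kl}
The function $\Kl$ on $k_m^\times$ takes each value $O(N^{\frac12+\frac1{p+1}+\varepsilon})$ times. It takes $\gg N^{1-\frac4{p+3}-\varepsilon}$ distinct values.
\end{theorem}

\begin{rem}
Fisher \cite{Fi} and Wan \cite{Wan2} proved that Kloosterman sums are distinct, apart from the action of Frobenius on $a$, when $p$ is large in terms of $m$. Theorem~\ref{t:Kl} concerns the opposite range, with $p$ fixed. For $p=3$ more is known, because the sums are then traces of elliptic curves \cite{KL}.
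\end{rem}

\begin{ex}
The Kloosterman sheaf of rank $n\ge2$ has slopes $0,1,\dots,n-1$ \cite{Sp,Wan1}. After a constant twist its monodromy group is $Sp(n)$ or $SL(n)$ \cite[Ch.~11]{K2}. By Remark~\ref{r:regular}, it has $\gg N^{1-\frac4{n+4}-\varepsilon}$ distinct Frobenius polynomials on $k_m^\times$.
\end{ex}

\subsection{Organization of the article}
In \S\ref{s:ram} we attach a $p$-adic character to a dominant eigenvalue and bound its ramification. In \S\ref{s:indep} we show that independent sheaves give linearly independent characters. Theorem~\ref{t:main} is proved in \S\ref{s:proof}. The remaining statements are deduced from it in \S\ref{s:monodromy}.

\section{Ramification of a dominant eigenvalue}\label{s:ram}

\subsection{Formulation}
Let $\log:\Qbar_p^\times\to\Qbar_p$ be the logarithm with $\log p=0$. Its kernel consists of the rational powers of $p$ multiplied by roots of unity.

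\begin{prop}\label{p:ram}
Let $\E$ be a normalized sheaf and let $0<s\le1$. Suppose that the smallest generic slope has multiplicity one, and that every other generic slope exceeds it by at least $s$. Let $U$ be a dense open subset on which the slopes are generic, and let $\lambda(x)$ be the eigenvalue of smallest slope. Then there are a finite extension $K/\BQ_p$ and a continuous homomorphism $\xi:\pi_1(U)\to K$ with the following properties.

(i) $\xi(F_x)=\log\lambda(x)$ for all $m$ and all $x\in U(k_m)$.

(ii) Let $C$ be a smooth connected curve over an algebraically closed field $\Omega\supset k$, with a $k$-morphism $C\to U$. Let $I$ be the inertia group at a point of the smooth compactification of $C$, and let $I^b$ be its ramification subgroups in the upper numbering. There is a constant $B$ such that for all real $\kappa\ge1$,
\[
v(\xi(g))\ge\kappa\quad\text{whenever } g\in I^b,\ b>B\kappa^Bp^{\kappa/s}.
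\]
\end{prop}

Estimates of this kind are due to Kramer-Miller \cite{KM}, who relates the logarithmic decay of Dwork and Sperber \cite{DS} to ramification. We include a direct proof of the form that we need. It occupies the rest of this section.

\subsection{Orders of poles}

\subsubsection{Notation}\label{sss:local}
In \S\S\ref{sss:local}--\ref{l:breaks} we assume that $K$ has residue field $\BF_q\subset\Omega$, with $q=p^f$. Let $\pi$ be a uniformizer of $K$, and define $e$ by $v(\pi)=1/e$. Put $R:=\cO_K\otimes_{W(\BF_q)}W(\Omega)$.

Let $\cO$ be the ring of series $y=\sum_{n\in\BZ}y_nt^n$ with $y_n\in R$ and $y_n\to0$ as $n\to-\infty$. It is a complete discrete valuation ring for $v(y):=\min v(y_n)$, with residue field $\Omega((t))$. Let $\cA$ be its field of fractions. Let $\cA^\dagger\subset\cA$ be the dense subfield of those series for which $v(y_{-n})$ grows at least linearly in $n$. Let $\sigma$ be the $K$-linear lift of the $q$-th power map with $\sigma(t)=t^q$.

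For $y\in\cO$ and real $\kappa\ge1$, put
\[
P(y,\kappa):=\max\bigl(\{0\}\cup\{n\mid v(y_{-n})<\kappa\}\bigr).
\]
This is the order of the pole of $y$ modulo elements of valuation $\ge\kappa$. For fixed $\kappa$ one has
\[
P(y+y')\le\max(P(y),P(y')),\quad P(yy')\le P(y)+P(y'),\quad P(\sigma y)=qP(y).
\]
If $y\in\cO\cap\cA^\dagger$ then $P(y,\kappa)\ll\kappa$. Call $y$ \emph{moderate} if $P(y,\kappa)\le B\kappa^Bp^{\kappa/s}$ for some $B$ and all $\kappa\ge1$.

\subsubsection{Units}
Let $y\in\cO^\times$, and let $o$ be the $t$-adic order of $y$ modulo $\pi$. Let $y'$ be the part of $t^{-o}y$ involving non-negative powers of $t$. Then
\begin{equation}\label{e:unit}
y=t^oy'(1+y''),\quad y'\in R[[t]]^\times,\quad y''\in\pi\cO,\quad P(y'',\kappa)\le P(y,\kappa)+|o|.
\end{equation}
In the geometric series for $(1+y'')^{-1}$, the terms of index $\ge e\kappa$ have valuation $\ge\kappa$. Hence
\begin{equation}\label{e:inverse}
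P(y^{-1},\kappa)\le|o|+e\kappa\,(P(y,\kappa)+|o|).
\end{equation}

\subsection{Two local lemmas}
We normalize the slopes of $\sigma$-linear operators so that $q\sigma$ has slope $1$.

\begin{lem}\label{l:decay}
Let $D$ be a finite-dimensional $\cA^\dagger$-space with a $\sigma$-linear operator $\varphi$ whose matrix is invertible. Suppose that $D\otimes\cA$ contains a $\varphi$-stable line of slope $0$, and that all slopes of the quotient are $\ge s$. Then this line has a generator $\omega$ such that $\varphi(\omega)=u\omega$ with $u\in\cO^\times$ moderate.
\end{lem}

\begin{proof}
Since the slopes are non-negative, $D\otimes\cA$ contains a $\varphi$-stable $\cO$-lattice $\Lambda$. Let $\omega$ generate the intersection of $\Lambda$ with the line. Then $\varphi(\omega)=u\omega$ with $u\in\cO^\times$. By the Dieudonn\'e--Manin theorem there is a constant $c$ such that, for all $j$, the matrix of $\varphi^j$ on $\Lambda/\cO\omega$ has valuation $\ge fsj-c$.

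Since $D$ is dense in $D\otimes\cA$, there is a basis $w_1,\dots,w_n$ of $\Lambda$ contained in $D$ with $w_1\equiv\omega \pmod{\pi}$. Rescale $\omega$ so that its first coordinate is $1$. This preserves the congruence. Write
\[
\varphi^j(w_1)=b_j\omega+\eta_j,\qquad \eta_j\in\cO w_2+\dots+\cO w_n.
\]
Then $b_j$ is the first coordinate of $\varphi^j(w_1)$, and $v(\eta_j)\ge fsj-c$. Applying $\varphi$ and taking first coordinates, we get
\begin{equation}\label{e:approx}
v\bigl(b_{j+1}-u\,\sigma(b_j)\bigr)\ge fsj-c.
\end{equation}

Modulo $\pi$ we have $\varphi^j(w_1)\equiv\varphi^j(\omega)$, so $b_j\equiv u^{1+q+\dots+q^{j-1}}$. Thus $b_j$ is a unit, and its reduction has $t$-adic order $O(q^j)$. The matrix $\Phi$ of $\varphi$ in our basis has entries in $\cO\cap\cA^\dagger$, and $b_j$ is an entry of $\Phi\,\sigma(\Phi)\cdots\sigma^{j-1}(\Phi)$. Therefore $P(b_j,\kappa)\ll\kappa q^j$. By \eqref{e:inverse},
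\[
P\bigl(b_{j+1}/\sigma(b_j),\kappa\bigr)\ll\kappa^2q^j,
\]
uniformly in $j$ and $\kappa$. Given $\kappa$, take the least $j\ge1$ with $fsj-c\ge\kappa$. Then $q^j\ll p^{\kappa/s}$, and \eqref{e:approx} gives $P(u,\kappa)\ll\kappa^2p^{\kappa/s}$.
\end{proof}

\subsubsection{The character of a unit}
Let $I$ be the absolute Galois group of $\Omega((t))$. Embed $\cO$ into
\[
\widetilde\cO:=\cO_K\otimes_{W(\BF_q)}W\bigl(\Omega((t))^{\mathrm{alg}}\bigr)
\]
by sending $t$ to its Teichm\"uller representative $[t]$. Then $\sigma$ extends as $1\otimes\mathsf F^f$, where $\mathsf F$ is the Frobenius of the Witt vectors.

For $u\in\cO^\times$, choose $z\in\widetilde\cO^\times$ with $u\sigma(z)=z$, and put $\rho_u(g):=g(z)/z$. This defines a character $\rho_u:I\to\cO_K^\times$, which depends multiplicatively on $u$.

\begin{lem}\label{l:breaks}
If $u$ is moderate, there is a constant $B$ such that $v(\log\rho_u(g))\ge\kappa$ whenever $\kappa\ge1$, $g\in I^b$ and $b>B\kappa^Bp^{\kappa/s}$.
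\end{lem}

\begin{proof}
Write $u=t^ou'(1+u'')$ as in \eqref{e:unit}. The character $\rho_t$ has order dividing $q-1$. The character $\rho_{u'}$ is trivial, because $u'\sigma(z)=z$ can be solved in $R[[t]]^\times$.

Choose a multiple $M$ of $q-1$ such that $\zeta:=(1+u'')^M-1$ lies in $p^2\cO$, and put $y:=\log(1+\zeta)$. The element $\zeta$ is moderate. We have $v(\zeta^i/i)\ge i$ and $P(\zeta^i/i,\kappa)\le iP(\zeta,\kappa+v(i))$. So $y$ is moderate as well.

For any $y^*\in\cO$, solve $\sigma(w)-w=y^*$ in $\widetilde\cO$ and put $\delta_{y^*}(g):=g(w)-w\in\cO_K$. The homomorphism $\delta_{y^*}:I\to\cO_K$ is $\cO_K$-linear in $y^*$, and it vanishes if $y^*\in R[[t]]$. For $y^*=y$ we can take $w\in p^2\widetilde\cO$. Using $z=\exp(-w)$, we find that $M\log\rho_u=-\delta_y$. So it is enough to prove the assertion for $\delta_y$.

Modulo $R[[t]]$ and elements of valuation $\ge\kappa$, the series $y$ is a finite sum of terms $\pi^j[at^{-n}]$ with
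\[
a\in\Omega,\qquad \theta:=j/e<\kappa,\qquad 1\le n\le P(y,\theta+1).
\]
Consider one such term. The homomorphism $\delta:=\delta_{[at^{-n}]}$ takes values in $W(\BF_q)$. If $\mathsf F^fw-w=[at^{-n}]$ and $a'\in\BF_q$, then $w':=\sum_{i=0}^{f-1}\mathsf F^i([a']w)$ satisfies $\mathsf Fw'-w'=[a'at^{-n}]$. Hence $\Tr([a']\delta)$ is the Artin--Schreier--Witt character of $[a'at^{-n}]$. By the conductor formula for these characters \cite{Br}, it vanishes modulo $p^i$ on $I^b$ for $b>np^{i-1}$. The trace form of $W(\BF_q)$ is perfect, so the same is true of $\delta$.

Take $i=\lceil\kappa-\theta\rceil$. We conclude that $\pi^j\delta$ has valuation $\ge\kappa$ on $I^b$ as soon as $b>np^{\kappa-\theta}$. Since $y$ is moderate and $s\le1$, for some $B'$ we have
\[
np^{\kappa-\theta}\ll\kappa^{B'}p^{\theta/s+\kappa-\theta}\le\kappa^{B'}p^{\kappa/s}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{p:ram}}
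Let $\mu$ be the smallest generic slope of $\E$. Choose $K$ containing $W(k)$ and $p^\mu$, and so large that the $F$-isocrystal provided by \S\ref{sss:facts}(B) is defined over $K$. View it as an overconvergent isocrystal over $K$ with a $K$-linear $q$-Frobenius structure. Divide this structure by $q^\mu$, and denote the result by $\varphi$.

The Newton polygon is constant on $U$. So the associated convergent $F$-isocrystal on $U$ has a slope filtration \cite{K1}, \cite[Cor.~4.2]{Ke1}. Its first step has rank $1$ and slope $0$. By \cite[Thm.~2.1]{Cr}, it corresponds to a continuous character $\rho:\pi_1(U)\to\cO_K^\times$, and $\rho(F_x)=N^{-\mu}\lambda(x)$. Hence $\xi:=\log\rho$ satisfies (i).

Property (ii) is unaffected by finite extensions of $k$. So we may replace $k$ by the residue field of $K$, and $\varphi$ by the corresponding power. Pull the overconvergent $F$-isocrystal back to $C$ and localize it at the given point of the compactification. This gives a pair $(D,\varphi)$ as in Lemma~\ref{l:decay}. The restriction of $\rho$ to $I$ is $\rho_u$, for the moderate unit $u$ of that lemma. Now apply Lemma~\ref{l:breaks}. \qed

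\section{Linear independence of the characters}\label{s:indep}

\subsection{Formulation}\label{ss:setup}
Let $\E_1,\dots,\E_r$ be as in Theorem~\ref{t:main}. Exactly one irreducible constituent of $\E_i$ carries the smallest generic slope. Let $\E_i^0$ be a normalized twist of this constituent. It satisfies the hypothesis of Proposition~\ref{p:ram} with $s=s_i$.

Choose a dense affine open $U\subset X$ on which all the $\E_i$ and $\E_i^0$ have their generic slopes. Let $\beta_i(x)$ be the eigenvalue of smallest slope of $\E_i^0$. Then $\lambda_i(x)=c_i^m\beta_i(x)$ for some $c_i\in\Qbar^\times$. Proposition~\ref{p:ram} gives, for a suitable $K$, a homomorphism
\[
\xi=(\xi_1,\dots,\xi_r):\pi_1(U)\to K^r,\qquad \xi_i(F_x)=\log\beta_i(x).
\]
Let $H\subset K^r$ be the image of the geometric fundamental group. It is a finitely generated $\BZ_p$-module.

\begin{prop}\label{p:span}
$H$ spans $K^r$ over $K$.
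\end{prop}

Independence only excludes linear relations with rational coefficients. To exclude the others we use the following transcendence theorem, much as Henniart \cite{He} does for abelian representations of Galois groups of number fields.

\begin{theorem}[Waldschmidt \cite{Wa}; see also \cite{Da}]\label{t:W}
Let $\mathsf M$ be an $r\times n$ matrix whose entries are $p$-adic logarithms of non-zero algebraic numbers. Suppose that $a^{\mathsf T}\mathsf Mb\ne0$ for all non-zero $a\in\BQ^r$ and $b\in\BQ^n$. Then the rank of $\mathsf M$ is at least $rn/(r+n)$.
\end{theorem}

\subsection{Proof of Proposition~\ref{p:span}}
For $a\in\BQ^r$ put $\xi_a:=\sum_i a_i\xi_i$.

\begin{lem}\label{l:infinite}
If $a\ne0$, the numbers $\xi_a(F_x)$ span a $\BQ$-vector space of infinite dimension.
\end{lem}

\begin{proof}
We may take $a\in\BZ^r$. Put $\beta(x):=\prod_i\beta_i(x)^{a_i}$, so that $\xi_a(F_x)=\log\beta(x)$. By \S\ref{sss:facts}(A), $\beta(x)$ has absolute value $1$ at all places not above $p$. An algebraic number with this property and with logarithm $0$ is a root of unity.

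Suppose that the span has finite dimension. By the last remark, there is a number field $L$ containing a positive power of every $\beta(x)$. Consider the function
\[
w\mapsto w(\beta(x))/w(N)
\]
on the valuations $w$ of $\Qbar$ with $w(p)=1$. It depends only on the restriction of $w$ to $L$. Its values are integer combinations, with coefficients $a_i$, of slopes of the $\E_i^0$ with respect to $w$. By \S\ref{sss:facts}, these slopes lie in a finite set independent of $x$ and $w$. So only finitely many functions occur, say $J$.

If $x,x'\in U(k_m)$ give the same function, then $\beta(x)/\beta(x')$ is a root of unity by Kronecker's theorem. Hence $\xi_a(F_x)$ takes at most $J$ values on $U(k_m)$, for every $m$.

For $m$ large, Chebotarev's theorem shows that the $F_x$ with $x\in U(k_m)$ fill a coset of the geometric subgroup in any given finite abelian quotient of $\pi_1(U)$. So the image of the geometric fundamental group under $\xi_a$ has at most $J$ elements. Being torsion-free, it is zero.

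It follows that $\xi_a(F_x)/m$ is a constant. Fix $x_0\in U(k_{m_0})$ and let $c$ be an $m_0$-th root of $\beta(x_0)$. Then $c^{-m}\beta(x)$ has logarithm $0$, so it is a root of unity, for all $m$ and all $x\in U(k_m)$. This contradicts independence.
\end{proof}

\subsubsection{End of the proof}
Let $V$ be the $\BQ$-vector space of $0$-cycles of degree $0$ on $U$. Sending a closed point to the value of $\xi_i$ on its Frobenius gives a linear map $V\to K$, which we again call $\xi_i$. If $Z\in V$ has integer coefficients, then $\xi(Z)\in H$, and each $\xi_i(Z)$ is the logarithm of an algebraic number. By Lemma~\ref{l:infinite}, the map $\xi_a:V\to K$ has infinite rank for every non-zero $a\in\BQ^r$.

Fix $n>r(r-1)$. For a finite-dimensional subspace $V_0\subset V$, the restrictions of the $\xi_i$ to $V_0$ are linear maps between finite-dimensional $\BQ$-spaces. So the condition that $\xi_a|_{V_0}$ has rank $<n+r$ defines a closed subset $Y(V_0)\subset\BP^{r-1}_\BQ$. It shrinks as $V_0$ grows. Choose $V_0$ for which it is minimal. Then $Y(V_0)$ has no rational points, since any such point could be removed by enlarging $V_0$.

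Regard $V_0^n$ as an affine space over $\BQ$. For a geometric point $a$ outside $Y(V_0)$, the tuples $(Z_1,\dots,Z_n)$ whose images under $\xi_a$ are linearly dependent form a subvariety of codimension $\ge r+1$. As $a$ varies in a variety of dimension $r-1$, these subvarieties all lie in one proper closed subset of $V_0^n$. Choose a rational tuple outside it and clear denominators.

The matrix $(\xi_i(Z_j))$ now satisfies the hypothesis of Theorem~\ref{t:W}. Its rank is therefore at least $rn/(r+n)>r-1$. Its columns belong to $H$, so $H$ spans $K^r$. \qed

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

\subsection{A family of finite abelian groups}
We keep the notation of \S\ref{ss:setup}. For a real number $\kappa\ge\max_i s_i^{-1}$, put $Q:=p^\kappa$ and
\[
\Lambda_Q:=\{z\in K^r\mid v(z_i)\ge s_i\kappa\text{ for all }i\}.
\]
Let $\Gamma_Q$ be the image of $\pi_1(U)$ in $K^r/\Lambda_Q$, and let $H_Q\subset\Gamma_Q$ be the image of $H$. Both groups are finite.

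\begin{lem}\label{l:size}
One has $|H_Q|\gg Q^h$.
\end{lem}

\begin{proof}
By Proposition~\ref{p:span}, $H$ contains a basis of $K^r$. Let $H'$ be its $\BZ_p$-span and let $\Delta$ be its determinant. Suppose that $H'\cap\Lambda_Q$ has index $p^j$ in $H'$. Then the determinant of a $\BZ_p$-basis of $H'\cap\Lambda_Q$ has valuation $j+v(\Delta)$. By the definition of $\Lambda_Q$, this valuation is at least $h\kappa$. So $|H_Q|\ge p^j\ge p^{-v(\Delta)}Q^h$.
\end{proof}

\begin{lem}\label{l:sums}
Let $\chi$ be a complex character of $\Gamma_Q$ that is non-trivial on $H_Q$. Then, uniformly in $Q$, $\chi$ and $m$,
\[
S(\chi):=\sum_{x\in U(k_m)}\chi(F_x)\ll Q^{1+\varepsilon}N^{d-1/2}.
\]
\end{lem}

\begin{proof}
We average over a family of curves. Embed $U$ into an affine space $\BA^n$, and let $\Sigma$ be the space of affine linear maps $\phi:\BA^n\to\BA^{d-1}$. Put
\[
\mathcal C:=\{(x,\phi)\in U\times\Sigma\mid\phi(x)=0\}.
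\]
This is a vector bundle over $U$, of rank $b:=\dim\Sigma-d+1$. (If $d=1$ then $\Sigma$ is a point and $\mathcal C=U$.)

Let $U'$ be the connected \'etale cover of $U_{\bar k}$ with group $H/pH$. By Bertini's theorem \cite[Thm.~6.3]{Jo}, there is a dense open $\Sigma_0\subset\Sigma$ over which the geometric fibers $\mathcal C_\phi$ are smooth connected affine curves whose preimages in $U'$ are connected. For such $\phi$, the group $\pi_1(\mathcal C_\phi)$ maps onto $H/pH$, and hence onto $H$. So $\chi$ is non-trivial on $\pi_1(\mathcal C_\phi)$.

After shrinking $\Sigma_0$, we may assume that over some finite surjective cover of $\Sigma_0$ the family $\mathcal C$ is the complement of disjoint sections in a smooth projective relative curve. None of these choices involves $Q$ or $\chi$.

Apply Proposition~\ref{p:ram}(ii) to $\xi_i$, with $s_i\kappa$ in place of $\kappa$, at each point at infinity of the geometric generic fiber. Since $p^{s_i\kappa/s_i}=Q$, the sum of the Swan conductors of $\chi$ on this fiber is $O(Q^{1+\varepsilon})$. By the semicontinuity theorem of Deligne and Laumon \cite{Lau}, the sum is no larger on any other fiber over $\Sigma_0$.

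The Grothendieck--Ogg--Shafarevich formula and Weil's theorem now show that the sum of $\chi(F_x)$ over $\mathcal C_\phi(k_m)$ is $O(Q^{1+\varepsilon}N^{1/2})$ for every $\phi\in\Sigma_0(k_m)$. The part of $\mathcal C$ lying outside $\Sigma_0$ has dimension $<b+d$. Summing over $\mathcal C(k_m)$, we get
\[
N^b\,|S(\chi)|\ll N^{b+d-1}\cdot Q^{1+\varepsilon}N^{1/2}+N^{b+d-1}.\qedhere
\]
\end{proof}

\subsection{End of the proof}
We may assume that $m$ is large. There are $O(N^{d-1})$ points of $X(k_m)$ outside $U$. They contribute $O(N^{d-1})$ to (i) and $O(N^{2d-1})$ to (ii), so we can discard them.

Suppose that $x,x'\in U(k_m)$ have the same trace on $\E_i$. The valuations of the other eigenvalues exceed that of the dominant one by at least $s_iv(N)$. Therefore
\[
v\bigl(\lambda_i(x)/\lambda_i(x')-1\bigr)\ge s_iv(N).
\]
Since $\lambda_i(x)/\lambda_i(x')=\beta_i(x)/\beta_i(x')$ and $m$ is large, we get $v(\xi_i(F_x)-\xi_i(F_{x'}))\ge s_iv(N)$. Thus, provided that $Q\le N$, \emph{two points with the same traces have the same Frobenius in $\Gamma_Q$.}

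The images of all the $F_x$ with $x\in U(k_m)$ lie in a single coset of $H_Q$. For $\gamma$ in this coset, let $n'(\gamma)$ be the number of $x$ whose Frobenius has image $\gamma$. Extend each character of $H_Q$ to $\Gamma_Q$ in one way. Fourier inversion and Parseval's identity give
\[
n'(\gamma)=\frac1{|H_Q|}\sum_\chi\chi(\gamma)^{-1}S(\chi),\qquad
\sum_\gamma n'(\gamma)^2=\frac1{|H_Q|}\sum_\chi|S(\chi)|^2,
\]
where $\chi$ runs through the chosen extensions. By Lemmas~\ref{l:size} and~\ref{l:sums},
\[
n'(\gamma)\ll N^dQ^{-h}+Q^{1+\varepsilon}N^{d-1/2},\qquad
\sum_\gamma n'(\gamma)^2\ll N^{2d}Q^{-h}+Q^{2+\varepsilon}N^{2d-1}.
\]
The first estimate with $Q=N^{1/(2h+2)}$ proves (i). The second with $Q=N^{1/(h+2)}$ proves (ii). Finally, (iii) follows from (ii) by the Cauchy--Schwarz inequality, because $|X(k_m)|\gg N^d$. \qed

\section{Independence and monodromy groups}\label{s:monodromy}

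\subsection{A criterion}
To check independence we may replace $X$ by a connected finite \'etale cover, regarded as a variety over its own field of constants. Indeed, a relation as in \S\ref{sss:dominant} pulls back to the cover. In this way we can make the monodromy group connected.

\begin{lem}\label{l:criterion}
In the situation of \S\ref{sss:G}, let $\chi$ be a character of $T$ and let $c\in\Qbar^\times$. Suppose that there is a dense open $U'\subset U$ such that $c^{-m}\chi(\gamma_x)$ is a root of unity for all $m$ and all $x\in U'(k_m)$. Then $\chi$ is orthogonal to all coroots.
\end{lem}

\begin{proof}
The character $\chi$ is an integer combination of weights of $\E$. By \S\ref{sss:facts}(A), the numbers $\chi(\gamma_x)$ therefore have bounded degree over $\BQ$. So our roots of unity have bounded order. After replacing $\chi$ and $c$ by powers, we have $\chi(\gamma_x)=c^m$. In particular, $c$ is an $\ell$-adic unit.

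Let $G'\subset G\times\BG_m$ be the Zariski closure of the image of $\pi_1(X)$ under the homomorphism sending $F_x$ to $(F_x,c^m)$. It maps onto $G$, so it contains $[G,G]\times\{1\}$.

Consider the function $\prod_w((w\chi)(\gamma)-z)$ of $(\gamma,z)\in T\times\BG_m$, where $w$ runs through the Weyl group. It extends to a regular conjugation-invariant function on $G\times\BG_m$. By Chebotarev's theorem, this extension vanishes on $G'$. So $\prod_w(w\chi-1)$ vanishes on the torus $T\cap[G,G]$. Since this torus is irreducible, some $w\chi$ is trivial on it, and then so is $\chi$.
\end{proof}

\subsection{Proof of Corollary~\ref{c:irreducible}}
Pass to a connected Galois cover on which the monodromy group is connected. The pullback of $\E$ is semisimple, and the Galois group permutes the isomorphism classes of its constituents transitively. So all constituents have the same generic slopes. Since the smallest slope has multiplicity one, the pullback is irreducible.

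As $\nu$ is dominant, we have $\lambda(x)=\chi(\gamma_x)$, where $\chi$ is the lowest weight. This weight is not orthogonal to all coroots, because the rank is at least $2$. By Lemma~\ref{l:criterion}, the family consisting of $\E$ alone is independent. Finally, $s\le1$ by \cite[Thm.~1.3.3(iii)]{DK}. So Theorem~\ref{t:main} applies with $h=s$. \qed

\subsection{Proof of Theorem~\ref{t:G}}
We may assume that $h(\E)>0$. For each $i$ with $\langle\alpha_i,\nu\rangle>0$, choose a character $\chi_i$ of $T$ such that
\[
\langle\chi_i,\check\alpha_i\rangle<0,\qquad \langle\chi_i,\check\alpha_j\rangle=0\ \text{ for }j\ne i.
\]
Let $\E_i$ be the sheaf given by the irreducible representation with lowest weight $\chi_i$.

The weight $\chi_i+\alpha_i$ occurs in this representation. Every weight other than $\chi_i$ is obtained from $\chi_i+\alpha_i$ by adding simple roots. So $\E_i$ has the dominant eigenvalue $\chi_i(\gamma_x)$, and its gap is $\langle\alpha_i,\nu\rangle$. No non-zero integer combination of the $\chi_i$ is orthogonal to all coroots, so the $\E_i$ are independent by Lemma~\ref{l:criterion}. By \eqref{e:gaps}, Theorem~\ref{t:main} applies to them with $h=h(\E)$.

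Let $n$ be the rank of $\E$. Since $T$ acts faithfully, at most $n!$ of its elements have a given characteristic polynomial. So the set of $x\in X(k_m)$ with a given Frobenius polynomial splits into at most $n!$ parts, on each of which all the traces $\tr(F_x,\E_i)$ are constant. This gives (i) and (ii), and (iii) follows from (ii). \qed

\subsection{Proof of Theorem~\ref{t:abelian}}
Let $g$ be the relative dimension of $A$, and let $\E$ be the semisimplification of its relative $H^1$. For every embedding of $\Qbar$ into $\Qbar_p$, the generic slopes of $\E$ are $0$ and $1$, each with multiplicity $g$. So $\bigwedge^g\E$ has a dominant eigenvalue with gap $1$. We claim that, for a suitable embedding, this single sheaf is independent.

To prove the claim we may assume that $G$ is connected. The geometric monodromy group is infinite, and its neutral component is semisimple \cite[1.3.9, 3.4.1]{De1}. So $G$ has a root. Its values on the $\gamma_x$ are quotients of two Frobenius eigenvalues of $A_x$, so they have absolute value $1$ at all places not above $p$.

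Suppose that $\nu$ is central for every embedding. Only finitely many embeddings matter, by \S\ref{sss:facts}(A). So on a dense open subset the values of our root would also be units above $p$, and hence roots of unity. This contradicts Lemma~\ref{l:criterion}. We can therefore choose the embedding, and a root $\alpha$, so that $\langle\alpha,\nu\rangle>0$.

The dominant eigenvalue of $\bigwedge^g\E$ is $\chi(\gamma_x)$, where $\chi$ is the sum of the weights of $\E$ of slope $0$. Decompose $\E$ into irreducible representations of the group generated by $T$ and the root subgroups of $\pm\alpha$. Within each summand the slopes are distinct, so its dimension is $1$ or $2$. A summand of dimension $1$ contributes $0$ to $\langle\chi,\check\alpha\rangle$, and a summand of dimension $2$ contributes $-1$. The second case occurs because $G$ acts faithfully. So $\langle\chi,\check\alpha\rangle\ne0$, and the claim follows from Lemma~\ref{l:criterion}.

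Isogenous fibers have the same trace on $\bigwedge^g\E$. Hence Theorem~\ref{t:main} with $h=1$ gives (i) and (ii).

For (iii), discard the $O(N^{d-1})$ non-ordinary fibers. A Frobenius eigenvalue of an ordinary fiber that lies in $L$ has slope $0$ or $1$ at each prime of $L$ above $p$. Given $m$, these slopes determine it up to a root of unity of $L$. So the number of possible Frobenius polynomials is bounded in terms of $L$ and $g$. Applying Theorem~\ref{t:main}(i) to each of them gives (iii). \qed

\subsection{Proof of Theorem~\ref{t:Kl}}
Let $b$ run through the $(p-1)/2$ squares in $\BF_p^\times$. Let $\E_b$ be the pullback of the rank $2$ Kloosterman sheaf on $\BG_m$ under multiplication by $b$ \cite{K2}. Its Frobenius polynomial at $a\in k_m^\times$ is $z^2+\Kl(ba)z+N$. We have $\Kl(ba)\equiv-1$ modulo the prime above $p$ of the $p$-th cyclotomic field. So the slopes of $\E_b$ are $0$ and $1$.

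Each $\E_b$ has geometric monodromy group $SL(2)$ \cite[Thm.~11.1]{K2}, and that of $\bigoplus_b\E_b$ is the product of these groups \cite{FKM}. Indeed, the wild inertia group at $\infty$ acts on $\operatorname{Sym}^2\E_b$ through the trivial character and the Artin--Schreier characters of $\pm4\sqrt{ba}$. So these symmetric squares are pairwise non-isomorphic, and the Goursat--Kolchin--Ribet criterion applies. By Lemma~\ref{l:criterion}, the $\E_b$ are independent.

For $c\in\BF_p^\times$, the automorphism of the cyclotomic field that raises the $p$-th roots of unity to the power $c$ sends $\Kl(a)$ to $\Kl(c^2a)$. So $\Kl(a)$ determines the traces of $F_a$ on all the $\E_b$, and conversely. It remains to apply Theorem~\ref{t:main} with $d=1$ and $h=(p-1)/2$. \qed

\begin{thebibliography}{CDSS}

\bibitem[Ab]{Ab} T.~Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. \textbf{31} (2018).

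\bibitem[Be]{Be} J.~Bella\"iche, \emph{Th\'eor\`eme de Chebotarev et complexit\'e de Littlewood}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem[Br]{Br} J.-L.~Brylinski, \emph{Th\'eorie du corps de classes de Kato et rev\^etements ab\'eliens de surfaces}, Ann. Inst. Fourier \textbf{33} (1983).

\bibitem[CDSS]{CDSS} A.~C.~Cojocaru, R.~Davis, A.~Silverberg and K.~E.~Stange, \emph{Arithmetic properties of the Frobenius traces defined by a rational abelian variety}, Int. Math. Res. Not. (2017).

\bibitem[Cr]{Cr} R.~Crew, \emph{$F$-isocrystals and $p$-adic representations}, Proc. Sympos. Pure Math. \textbf{46}, Part 2 (1987).

\bibitem[Da]{Da} S.~Dasgupta, \emph{Ranks of matrices of logarithms of algebraic numbers I: the theorems of Baker and Waldschmidt--Masser}, Essent. Number Theory \textbf{2} (2023).

\bibitem[De1]{De1} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980).

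\bibitem[De2]{De2} P.~Deligne, \emph{Finitude de l'extension de $\BQ$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. \textbf{12} (2012).

\bibitem[DK]{DK} V.~Drinfeld and K.~S.~Kedlaya, \emph{Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. \textbf{13} (2017).

\bibitem[DS]{DS} B.~Dwork and S.~Sperber, \emph{Logarithmic decay and overconvergence of the unit root and associated zeta functions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{24} (1991).

\bibitem[Fi]{Fi} B.~Fisher, \emph{Distinctness of Kloosterman sums}, Contemp. Math. \textbf{133} (1992).

\bibitem[FKM]{FKM} \'E.~Fouvry, E.~Kowalski and Ph.~Michel, \emph{A study in sums of products}, Philos. Trans. Roy. Soc. A \textbf{373} (2015).

\bibitem[He]{He} G.~Henniart, \emph{Repr\'esentations $\ell$-adiques ab\'eliennes}, S\'eminaire de th\'eorie des nombres, Paris 1980--81, Birkh\"auser, 1982.

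\bibitem[Il]{Il} L.~Illusie, \emph{Ordinarit\'e des intersections compl\`etes g\'en\'erales}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[Jo]{Jo} J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.

\bibitem[K1]{K1} N.~M.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979).

\bibitem[K2]{K2} N.~M.~Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies \textbf{116}, 1988.

\bibitem[K3]{K3} N.~M.~Katz, \emph{Lang--Trotter revisited}, Bull. Amer. Math. Soc. \textbf{46} (2009).

\bibitem[KL]{KL} N.~M.~Katz and R.~Livn\'e, \emph{Sommes de Kloosterman et courbes elliptiques universelles en caract\'eristiques 2 et 3}, C. R. Acad. Sci. Paris \textbf{309} (1989).

\bibitem[Ke1]{Ke1} K.~S.~Kedlaya, \emph{Notes on isocrystals}, J. Number Theory \textbf{237} (2022).

\bibitem[Ke2]{Ke2} K.~S.~Kedlaya, \emph{\'Etale and crystalline companions, II}, arXiv:2008.13053.

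\bibitem[Ko]{Ko} E.~Kowalski, \emph{The large sieve, monodromy and zeta functions of curves}, J. reine angew. Math. \textbf{601} (2006).

\bibitem[KM]{KM} J.~Kramer-Miller, \emph{The monodromy of unit-root $F$-isocrystals with geometric origin}, Compos. Math. \textbf{158} (2022).

\bibitem[Laf]{Laf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem[LT]{LT} S.~Lang and H.~Trotter, \emph{Frobenius distributions in $GL_2$-extensions}, Lecture Notes in Math. \textbf{504}, 1976.

\bibitem[Lau]{Lau} G.~Laumon, \emph{Semi-continuit\'e du conducteur de Swan (d'apr\`es P.~Deligne)}, Ast\'erisque \textbf{82--83} (1981).

\bibitem[MMS]{MMS} M.~R.~Murty, V.~K.~Murty and N.~Saradha, \emph{Modular forms and the Chebotarev density theorem}, Amer. J. Math. \textbf{110} (1988).

\bibitem[Se]{Se} J.-P.~Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981).

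\bibitem[Sp]{Sp} S.~Sperber, \emph{Congruence properties of the hyperkloosterman sum}, Compos. Math. \textbf{40} (1980).

\bibitem[Wa]{Wa} M.~Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables}, Invent. Math. \textbf{63} (1981).

\bibitem[Wan1]{Wan1} D.~Wan, \emph{Newton polygons of zeta functions and $L$ functions}, Ann. of Math. \textbf{137} (1993).

\bibitem[Wan2]{Wan2} D.~Wan, \emph{Minimal polynomials and distinctness of Kloosterman sums}, Finite Fields Appl. \textbf{1} (1995).

\bibitem[Zy]{Zy} D.~Zywina, \emph{The Sato--Tate law for Drinfeld modules}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\end{thebibliography}
\end{document}
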